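\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\tO}{\widetilde O}
\newcommand{\hx}{\hat x}
\newcommand{\sA}{\mathsf A}
\newcommand{\st}{\mathsf t}
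\newcommand{\sv}{\mathsf v}
\newcommand{\norm}[1]{\lVert #1\rVert}
\allowdisplaybreaks[2]
\title[Blowup for generalized SQG]{Finite-time blowup for all unforced generalized SQG equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $0<\beta<2$ we construct a smooth compactly supported datum on $\R^2$ for which the unforced active scalar equation with velocity $\nabla^\perp(-\Delta)^{\beta/2-1}\theta$ blows up in finite time. Thus the two-dimensional Euler equation, $\beta=0$, is the only globally regular member of the family. The singularity comes from a cascade of filaments. A long unstable wave on each filament creates a hyperbolic trajectory, which stretches the next one. The faster instabilities are suppressed by adjusting the initial datum. The adjustment has polynomial cost because the second variation of the energy of a strained filament is monotone in time.
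\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the generalized surface quasi-geostrophic (SQG) equations on $\R^2$,
\begin{equation}\label{eq:gsqg}
\theta_t+u\cdot\nabla\theta=0,\qquad u=\cT\theta=\nabla^\perp(G*\theta),\qquad G(\mathbf x)=-|\mathbf x|^{-\beta},
\end{equation}
where $0<\beta<2$, $\mathbf x=(x,y)$ and $\nabla^\perp=(\partial_y,-\partial_x)$. Up to a constant factor, which can be absorbed into $\theta$, we have $\cT=\nabla^\perp(-\Delta)^{\beta/2-1}$. With the latter formula, $\beta=0$ gives the Euler equation, whose smooth solutions are global, and $\beta=1$ gives SQG.

We prove the following.

\begin{theorem}\label{thm:blowup}
For every $\beta\in(0,2)$ there is $\theta_{\rm in}\in C_c^\infty(\R^2)$ such that the smooth solution of \eqref{eq:gsqg} with this datum has maximal lifespan $0<T_*\le1$. In particular $\norm{\theta(t)}_{H^4}\to\infty$ as $t\to T_*$, while all $L^p$ norms of $\theta$ are conserved.
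\end{theorem}

Hence, for $0\le\beta<2$, global regularity holds if and only if $\beta=0$. By the scaling $\theta\mapsto\lambda\theta(\lambda t)$, there are singular solutions with arbitrarily small data. We make no claim about the blowup profile or about stability.

\subsection{Relevant prior work}
Constantin, Majda and Tabak \cite{CMT} posed the regularity problem for SQG as a model of the three-dimensional Euler problem. The family \eqref{eq:gsqg} is studied in \cite{CCW,CCCGW}. In \cite{CCW} global regularity is extended to a doubly logarithmic modification of the Euler equation. Theorem~\ref{thm:blowup} shows that it fails for every power modification.

For smooth solutions without boundary, Kiselev and Nazarov \cite{KN} obtained large finite growth. He and Kiselev \cite{HK} obtained solutions that either grow exponentially or blow up. In the half-plane, for a range of $\beta$, singularities are known for patches \cite{KRYZ} and for smooth data \cite{Zla}, and the boundary drives these constructions. In the plane, for $1<\beta<2$, C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM} proved blowup with a force of finite Sobolev regularity above the well-posedness threshold. The instability of SQG filaments is described in \cite{HPGS}. Scott and Dritschel \cite{SD} found numerically a singular cascade of such instabilities for patches, and we owe the physical picture to them.

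Our starting point is the work of Dai \cite{Dai} on the unforced incompressible porous media (IPM) equation; see also Zheng \cite{Zheng}. It combines the layer cascade of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} with ideas from the Euler construction of OpenAI \cite{OAI}. From these papers we take the general plan: every stage is an exact solution, every layer is present at time zero, and errors are removed by changing the datum. Their amplification mechanism and their pressure bound are not available for \eqref{eq:gsqg}.

We also use several classical ideas: Arnold's second variation \cite{Arn}, positive commutators \cite{Mou}, the duality between observation and control \cite{Lions}, high-order approximation of unstable solutions \cite{Gre}, and the correction of approximate solutions through a polynomially bounded right inverse \cite{TZ}.

Section~\ref{sec:local} contains the local theory and a shadowing result, and Section~\ref{sec:heur} explains the construction. Section~\ref{sec:amp} treats the flat filament and the wave. One step of the cascade is carried out in Section~\ref{sec:iter} and iterated in Section~\ref{sec:ind}.

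\textbf{Notation.}
We fix $\beta$ and put $b=\min(\beta,1)$. All constants may depend on $\beta$. On a time interval $[0,t_*]$, we write $\norm f_m$ and $|f|_m$ for the norms of $L^2_tH^m$ and $L^\infty_tH^m$. The cutoff $\chi_0$ is smooth, even, nonincreasing on $\R_+$, equal to one on $[-1,1]$ and supported in $[-2,2]$.

For families depending on $\eps\to0$ we put $\Lambda=\log(1/\eps)$. We write $f\preceq g$, or $f=\tO(g)$, if $|f|\le\eps^{-o(1)}g$. The symbols $\lesssim$, $\asymp$ and $O$ involve only constants. In integrals, a prime denotes evaluation at the integration variable, except in $F'$, $U'$ and $W_0'$, which are derivatives.

\section{Local theory and elementary identities}\label{sec:local}

The operator $\cT$ is skew-adjoint and of order $\beta-1$. For a vector field $\mathbf b$,
\begin{equation}\label{eq:comm}
\int r\,\mathbf b\cdot\cT r=\frac12\iint(\mathbf b-\mathbf b')\cdot\nabla^\perp G(\mathbf x-\mathbf x')\,r\,r'.
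\end{equation}
This commutator structure yields the usual local theory \cite{CMT,CCW,CCCGW}. Smooth compactly supported data and forces have a unique smooth solution, which continues as long as its $H^4$ norm does not tend to infinity. The same energy estimates, applied to differences, show that existence on a closed time interval is an open condition, and that the solution depends differentiably on the datum and the force.

Let $\theta$ be smooth and compactly supported on $[0,t_*]\times\R^2$, not necessarily a solution. Let $\Phi$ be the flow of $u=\cT\theta$, and put
\[
D_t=\partial_t+u\cdot\nabla,\qquad \cE[\theta]=D_t\theta,\qquad \cL r=D_tr+\nabla\theta\cdot\cT r,
\]
\[
\fd_m(r)=\norm{\cL r}_m+\norm{r(0)}_{H^m}+\norm{r(t_*)}_{H^m}.
\]
Let $\Sigma$ be the set of labels whose trajectories meet $\supp\nabla_{t,\mathbf x}\theta$. Fix a large integer $m_0$. For $P\ge2$, we call $\theta$ \emph{$P$-regular} if
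\[
P^{-1}\le t_*\le1,\qquad \supp\theta(t)\subset B_P,\qquad |\theta|_{m_0}\le P,\qquad |\nabla\Phi|\le P\ \text{ on }[0,t_*]\times\Sigma .
\]
We call it \emph{$P$-admissible} if, in addition,
\begin{equation}\label{eq:obs}
\norm r_0\le P\,\fd_0(r)\qquad\text{for all smooth compactly supported }r.
\end{equation}
Thus linearized solutions may grow very fast, but cannot be large in the middle of the interval and small at both ends. Nothing is assumed about the flow where $\theta$ is locally constant.

Since $\det\nabla\Phi=1$, the linearized flow along a trajectory from $\Sigma$ is bounded by $P^2$ between any two times. Duhamel's formula and a continuity argument extend this bound, up to a constant, to a $P^{-C}$-neighborhood of $\Sigma$. They also extend it to velocities within $P^{-C}$ of $u$ in $C^1$, whose trajectories stay close to those of $u$. Higher derivatives of $\Phi$ on this neighborhood solve triangular linear systems. They are therefore bounded by quantities of the form
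\[
P_m=(P+|\theta|_{C_m})^{C_m}.
\]
We fix a $P^{-C}$-neighborhood $\cO$ of $\Sigma$ such that all this holds on the neighborhood of twice the radius. We also fix a cutoff $\chi_\Sigma$ at this scale, equal to one near $\Sigma$ and supported in the neighborhood of half the radius. The integer $m_0$ is so large that $P_m$ can be replaced by $P^C$ in all estimates of order $|m|\le4$ below.

\begin{lemma}\label{lem:prop}
Let $\theta$ be $P$-regular.
\begin{itemize}
\item[(a)] For $m\ge m_0$, we have $|\theta|_m\le P^{C_m}(\norm{\theta(0)}_{H^m}+|\cE[\theta]|_m)$.
\item[(b)] If $r$ is supported in $\Phi(\cO)$, then $|r|_2\le P^C(\norm r_0+\fd_2(r))$.
\item[(c)] If $\norm r_0\le P\fd_2(r)$ for all such $r$, then $\theta$ is $P^C$-admissible.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The fields $Z_i=\Phi_*(\chi_\Sigma\partial_i)$ satisfy $D_tZ_i=Z_i\cdot\nabla u$. The energy
\[
E=\sum\norm{\nabla^m\theta[Z_{i_1},\dots,Z_{i_m}]}_{L^2}^2
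\]
is comparable to $\norm{\nabla^m\theta}_{L^2}^2$ within a factor $P^{C_m}$. In $dE/dt$, the terms with one derivative on $u$ cancel those containing $D_tZ_i$. The terms with $m$ derivatives on $u$ have the form $\sum\int c_{IJ}\,\partial^I\theta\,\nabla\theta\cdot\cT\partial^J\theta$ with $c_{IJ}=c_{JI}$, so they are commutators of order $\beta-2$. The other terms have between $2$ and $m-1$ derivatives on $u$. Hence
\[
\tfrac d{dt}E^{1/2}\le P^{C_m}\bigl(\norm\theta_{H^{m-\min(1,2-\beta)}}+\norm{\cE[\theta]}_{H^m}\bigr).
\]
Integrate in time and interpolate between $H^m$ and $L^2$.

(b) Let $\tilde\chi$ be a cutoff equal to one near $\Sigma$ and supported in the doubled neighborhood. In labels,
\[
\cL(\tilde\chi\rho)=\tilde\chi(\partial_t+A)\rho,\qquad
A\rho=\bigl[\nabla\theta\cdot\cT\bigl((\tilde\chi\rho)\circ\Phi^{-1}\bigr)\bigr]\circ\Phi .
\]
The operator $A$ is pseudodifferential of order $\beta-1$, with seminorms bounded by quantities $P_m$. Since $\Phi$ preserves area, $A+A^*$ has order $\beta-2$. Thus
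\[
\bigl|\tfrac d{dt}\norm\rho_{H^m}\bigr|\le P_m\norm\rho_{H^{m+\beta-2}}+\norm{(\partial_t+A)\rho}_{H^m}.
\]
By interpolation, for $m\ge0$ and any $t_0$,
\begin{equation}\label{eq:label}
|\rho|_m\le P_m\bigl(\norm\rho_{-2}+\norm{(\partial_t+A)\rho}_m+\norm{\rho(t_0)}_{H^m}\bigr).
\end{equation}
The same holds for $-\partial_t+A^*$. Taking $\tilde\chi=1$ on $\cO$ proves (b).

(c) We work in labels. The part $(1-\chi_\Sigma)r$ is only transported. So this part, and its velocity on $\Phi(\Sigma)$, are bounded in $L^2$ by $P^C\fd_0(r)$. It remains to estimate $\rho=\chi_\Sigma r$. Take $\tilde\chi$ supported in $\cO$ and equal to one on $\supp\chi_\Sigma$, and put $J_\lambda=(1-\lambda^{-2}\Delta)^{-1}$. Since $[A,J_\lambda]=\lambda^{-2}J_\lambda[A,\Delta]J_\lambda$ and $[A,\Delta]$ has order $\beta$,
\[
\norm{(\partial_t+A)J_\lambda\rho}_2\le P^C\bigl(\lambda^2\fd_0(r)+\lambda^{\beta-2}\norm{J_\lambda\rho}_2\bigr).
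\]
If $\lambda$ is a large power of $P$, then \eqref{eq:label} gives $\norm{J_\lambda\rho}_2\le P^C(\norm\rho_0+\lambda^2\fd_0(r))$. Apply the hypothesis to $\tilde\chi J_\lambda\rho$ and use $\norm{\rho-J_\lambda\rho}_0\le\lambda^{-2}\norm{J_\lambda\rho}_2$. This gives $\norm\rho_0\le P^C\lambda^2\fd_0(r)+P^C\lambda^{\beta-2}\norm\rho_0$, and the last term is absorbed.
\end{proof}

\begin{lemma}[Stability and right inverse]\label{lem:inverse}
Let $\theta$ be $P$-admissible. Suppose that $\nabla_{t,\mathbf x}\tilde\theta$ is supported in $\Phi(\cO)$, and that $|\tilde\theta-\theta|_{m_0}\le\eta$, where $\eta$ is a sufficiently large negative power of $P$. Then $\tilde\theta$ is $P^C$-admissible.

If also $|\cE[\tilde\theta]|_3\le\eta$, there is a linear map $f\mapsto(r,\xi)$, defined for smooth $f$ supported in $\Phi(\cO)$, such that
\[
\tilde\cL r=f,\quad r(0)=\chi_\Sigma\xi,\quad \supp\hat\xi\subset B_{P^C},\quad
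\norm\xi_{L^2}+|r|_0\le P^C\norm f_0,\quad |r|_m\le\tilde P_m\norm f_m .
\]
\end{lemma}
\begin{proof}
The remarks on flows show that $\tilde\theta$ is $P^C$-regular. We have $\norm{(\tilde\cL-\cL)r}_0\le P^C\eta\norm r_1$. So \eqref{eq:obs} and Lemma~\ref{lem:prop}(b) give the hypothesis of Lemma~\ref{lem:prop}(c) for $\tilde\theta$.

For the second claim, form $A$ from $\tilde\theta$, with $\tilde\chi=1$ on the labels whose trajectories meet $\Phi(\cO)$. Let $-\phi_t+A^*\phi=g$ and $\phi(t_*)=0$. In physical coordinates put $r=\nabla^\perp\phi\cdot\nabla\tilde\theta$. Then $D_t\phi=-\tilde\chi\,G*r-g$, and therefore
\[
\tilde\cL r=-\nabla^\perp g\cdot\nabla\tilde\theta+\nabla^\perp\phi\cdot\nabla\cE[\tilde\theta],\qquad r(t_*)=0.
\]
Use \eqref{eq:obs} for $r$, then the equation for $\phi$, and then \eqref{eq:label}. We obtain
\[
|\phi|_2\le P^C\bigl(\norm g_2+\norm{\chi_\Sigma\phi(0)}_{H^1}+\eta|\phi|_2\bigr).
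\]
Let $\Pi$ be the projection onto frequencies below a large power of $P$. The high frequencies of $\chi_\Sigma\phi(0)$ and the last term can be absorbed, so
\[
|\phi|_2\le P^C\bigl(\norm g_2+\norm{\Pi\chi_\Sigma\phi(0)}_{L^2}\bigr).
\]
Thus $(g,\Pi\chi_\Sigma\phi(0))\mapsto\iint f\phi$ is a bounded functional. By the Riesz theorem there are $\rho\in L^2_tH^{-2}$ and $\xi=\Pi\xi$, linear in $f$ and bounded by $P^C\norm f_0$, with $(\partial_t+A)\rho=f$ and $\rho(0)=\chi_\Sigma\xi$. By uniqueness $\rho$ is the smooth solution of this Cauchy problem, and \eqref{eq:label} gives the estimates.
\end{proof}

The first paragraph of this proof, and Lemma~\ref{lem:prop}(b),(c), do not use the relation $u=\cT\theta$. So \eqref{eq:obs} also survives the addition to $u$ of a divergence-free field of size $\eta$ in $H^{m_0}$.

\begin{proposition}[Shadowing]\label{prop:shadow}
Let $\theta$ be $P$-admissible, with $|\theta|_{2m_0}+|\cE[\theta]|_{2m_0}\le P$. Suppose that $\eta=|\cE[\theta]|_0$ is at most a sufficiently large negative power of $P$. Then there is a $P^C$-admissible solution $\theta^+$ of \eqref{eq:gsqg} on $[0,t_*]$ with
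\[
\theta^+(0)=\theta(0)+\chi_\Sigma\xi,\qquad \supp\hat\xi\subset B_{P^C},\qquad \norm\xi_{L^2}+|\theta^+-\theta|_0\le P^C\eta .
\]
\end{proposition}
\begin{proof}
Let $K=2P^C\eta$, with the constant of Lemma~\ref{lem:inverse}, and let $\eta_0$ be the threshold in that lemma. Consider the set of $\lambda\in[0,1]$ for which there are $\xi=\Pi\xi$ and a smooth $\theta_\lambda$ on $[0,t_*]$ with
\[
\begin{gathered}
\cE[\theta_\lambda]=(1-\lambda)\cE[\theta],\qquad\theta_\lambda(0)=\theta(0)+\chi_\Sigma\xi,\\
\norm\xi_{L^2}+|\theta_\lambda-\theta|_0\le K\lambda,\qquad|\theta_\lambda-\theta|_{m_0}\le\eta_0.
\end{gathered}
\]
It contains $0$. The gradient of $\theta_\lambda$ is supported on trajectories that start in $\supp\chi_\Sigma$ or meet $\supp\cE[\theta]$, and these stay in $\Phi(\cO)$. So Lemma~\ref{lem:inverse} applies to $\theta_\lambda$, and Lemma~\ref{lem:prop}(a) bounds all its Sobolev norms. By compactness the set is closed.

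Interpolation between $L^2$ and $H^{2m_0}$ improves the last condition to $\eta_0/2$. If $\lambda<1$, move $\xi$ in the direction given by Lemma~\ref{lem:inverse} for $f=-\cE[\theta]$. By differentiable dependence, slightly larger values of $\lambda$ belong to the set. Hence it contains $1$.
\end{proof}

\section{Heuristics of the construction}\label{sec:heur}

\subsection{The filament and its wave}
Place a strip of small amplitude $a$ in a region where the background scalar is constant. Suppose that the background flow stretches it to width $w_*$. The shear inside the strip is then $h=aw_*^{-\beta}$, which can be very large because $\beta>0$.

A wave of wavenumber $\alpha/w_*$, with $\alpha\ll1$, grows at a rate of about $h\alpha\delta$, where $\delta=\alpha^b$. If it changes the width by a fraction $\mu$, the particles near the center line move like a pendulum, with hyperbolic rate $h\alpha\sqrt\mu$ at a neck. The wave stays linear while $\mu\ll\delta$, since the scalar is constant at the center. In the range
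\[
\delta^2\ll\mu\ll\delta
\]
the neck therefore stretches material lines by a huge factor before the wave changes. This range is empty for $\beta=0$.

\subsection{Approximate and exact perturbations}
Waves with $\alpha\asymp1$ grow much faster than ours. They are excited by every error, and by the next filament. We remove them with Proposition~\ref{prop:shadow}, which requires \eqref{eq:obs}.

The linearized equation is Hamiltonian with an indefinite energy $Q$. Stretching lowers the wavenumber of each mode relative to the width. It also weakens the background shear relative to the shear of the strip. If the two shears have the same sign, both effects decrease $Q$. For a solution that is small at both ends of the time interval, the total decrease is small, and this controls the solution. The strain must be positive along the whole filament, so we shape the wave to provide such a strain at the next stage.

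\subsection{Iteration mechanism}
A stage has a small parameter $\eps$ and width $w_*\approx\eps^M$. All its bounds are polynomial in $1/\eps$, while its neck stretches by $\exp(\Lambda^3)$. The next parameter is $\exp(-\Lambda^2)$, so the old bounds cost only a factor $\eps^{-o(1)}$ at the new stage. We let $M\to\infty$ slowly, which makes the limiting datum smooth.

\subsection{Comparison with the construction for IPM}
In \cite{Dai,Zheng}, a linear background amplifies a plane wave exponentially. The multiplier in \eqref{eq:gsqg} is odd, so this does not happen here; see the discussion in \cite{CDLM}. We use the instability of a strip instead. The monotonicity of $Q$ takes over the role of the upper bound for the pressure Hessian.

\section{Principal amplification and persistence}\label{sec:amp}

\subsection{The flat filament}
Let $J=\{s:||s|-1|\le\iota_0\}$, with $\iota_0\le1/10$. Let $F$ be smooth, even and nonincreasing in $|s|$, with $F(0)=1$, $F(2)=0$ and $\supp F'$ in the interior of $J$. The measure $d\fm=-F'\,ds$ is odd, and has mass one on $J_+=J\cap\R_+$.

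We write $\langle f,g\rangle$ for the indefinite product of $L^2(\fm)$, and $\norm g$ for the norm of $L^2(|\fm|)$. We put $\bar g=\frac12\int g\,|d\fm|$ and $g^\perp=g-\bar g$.

For $\vk>0$ let
\[
k_\vk(r)=\int_\R\frac{\cos(\vk z)\,dz}{(z^2+r^2)^{\beta/2}},\qquad \ell(\vk)=k_\vk(1),\qquad
k_0(r)=\lim_{\vk\to0}\bigl(k_\vk(r)-\ell(\vk)\bigr)=c_\beta\frac{1-|r|^{1-\beta}}{1-\beta},
\]
where $c_\beta>0$, and $k_0=-c_\beta\log|r|$ if $\beta=1$. The Fourier transform of $k_\vk$ is a positive multiple of $(\vk^2+\xi^2)^{\beta/2-1}$. As $\vk\to0$, the Bessel function $\ell$ is comparable to $\vk^{\beta-1}$ if $\beta<1$ and to $\log(1/\vk)$ if $\beta=1$, and it tends to $c_\beta/(\beta-1)$ if $\beta>1$.

The strip $\theta=F(y)$ has velocity $(U(y),0)$, where $U=k_0*\fm$. A displacement $g(s)\mathrm e^{i\vk x}$ of its level lines obeys $g_t+i\vk\cH_\vk g=0$, where
\[
\cH_\vk g=Ug-k_\vk*(g\fm).
\]
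We use the same formula for $\vk=0$. Since $|1-\cos\vk z|\le\min(\vk^2z^2,2)$, we have, for small $\vk$,
\begin{equation}\label{eq:expand}
\cH_\vk g=\cH_0g-\ell\int g\,d\fm+O(\vk^2\ell\norm g).
\end{equation}
The remainder is a convolution with $g\fm$, so $s$-derivatives can be moved onto $gF'$.

\begin{lemma}\label{lem:flat}
For sufficiently small $\iota_0$, the following hold.
\begin{itemize}
\item[(a)] We have $sU>0$ on $J$, $U(0)=0<U'(0)$, and $\langle g,\cH_0g\rangle\asymp\norm{g^\perp}^2$.
\item[(b)] There is a smooth odd function $e$ on $J$ with $\cH_0e=1$. The numbers $c_0=\int e\,d\fm$ and $c_1=1+\int k_0e\,d\fm$ are positive.
\item[(c)] For small $\vk$, we have $c_0\ell-1\asymp\ell$ and $\langle1,\cH_\vk1\rangle\asymp\vk^2\ell$.
\item[(d)] Let $\mathcal V=\{p:\langle p,1\rangle=\langle p,e\rangle=0\}$. Every $g$ is uniquely $\eta+\mu e+p$, with constants $\eta,\mu$ and $p\in\mathcal V$. The operator $\cH_0$ is invertible on $\mathcal V$, in $L^2(|\fm|)$ and in each $H^m(J)$.
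\end{itemize}
\end{lemma}
\begin{proof}
The kernel $k_0$ decreases in $|r|$ and changes sign at $|r|=1$. This gives the signs in (a). It also shows that $k_0(s-s')\,d\fm\,d\fm'\ge c|d\fm||d\fm'|$. So (a) follows from
\[
\langle g,\cH_0g\rangle=\tfrac12\iint k_0(s-s')|g-g'|^2d\fm\,d\fm'.
\]
For odd $e$, the equation $\cH_0e=1$ on $J_+$ reads
\[
\int_{J_+}[k_0(s-s')+k_0(s+s')](e-e')\,d\fm'+2e\int_{J_+}|k_0(s+s')|\,d\fm'=1 .
\]
The bracket is positive for small $\iota_0$; for $\beta<1$ this uses $2^{1-\beta}<2$. The equation is thus solvable by contraction in $C(J_+)$, and the maximum principle gives $2e\to1/|k_0(2)|$ uniformly as $\iota_0\to0$. Hence $c_0\to1/|k_0(2)|$ and $c_1\to1$. The solution is smooth because $U\ne0$ on $J$ and convolution with $k_0$ gains $2-\beta$ derivatives.

If $\beta>1$, then $c_0\ell(0+)\to(1-2^{1-\beta})^{-1}>1$. If $\beta\le1$, then $\ell(0+)=\infty$. This proves the first part of (c). The second follows from
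\[
\langle1,\cH_\vk1\rangle=c\int\bigl(|\xi|^{\beta-2}-(\vk^2+\xi^2)^{\beta/2-1}\bigr)|\hat\fm|^2d\xi,
\]
since $|\hat\fm|\asymp|\xi|$ near zero. Finally, $\langle1,1\rangle=\langle e,e\rangle=0$, and $\cH_0$ is symmetric with $\cH_01=0$ and $\cH_0e=1$. So $\mathcal V$ is an invariant complement of $\operatorname{span}(1,e)$. Invertibility follows from (a) and the same smoothing property.
\end{proof}

We fix such a profile. Put $\varrho=(1-b)/2$ and $\vk_1=\min(\vk,1)$, and define
\[
\cN_\vk=\norm{g^\perp}^2+\vk_1^{2-2\varrho}|\bar g|^2+\vk_1^{-2\varrho}\Bigl|\int g\,d\fm\Bigr|^2,\qquad
\cD_\vk=\int\vk^2(\vk^2+\xi^2)^{\beta/2-2}|\widehat{g\fm}|^2d\xi .
\]

\begin{lemma}\label{lem:coercive}
There are constants $c,C>0$ such that, for all $\vk>0$,
\begin{align}
\cN_\vk&\lesssim\langle g,\cH_\vk g\rangle+C\log(2/\vk_1)\,\cD_\vk&&\text{if }\beta\le1,\label{eq:co1}\\
\cN_\vk&\lesssim\langle\cH_\vk g,\cH_\vk^2g\rangle-c\langle g,\cH_\vk g\rangle+C\cD_\vk&&\text{if }\beta>1.\label{eq:co2}
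\end{align}
\end{lemma}
\begin{proof}
First let $\vk\le\vk_0$, with $\vk_0$ small. Suppose $\beta\le1$. We expand $\widehat{g\fm}$ to first order on $|\xi|\le\vk$ and use $\int s\,d\fm>0$. This gives
\[
\cD_\vk\ge c\vk^{\beta-1}\Bigl(\Bigl|\int g\,d\fm\Bigr|^2+\vk^2|\bar g|^2\Bigr)-C\vk^{1+\beta}\norm{g^\perp}^2 .
\]
Multiply by $C\ell\vk^{1-\beta}$, and use \eqref{eq:expand} and Lemma~\ref{lem:flat}(a). This proves \eqref{eq:co1}.

Suppose $\beta>1$, and write $g=\eta+\mu e+p$. Then $\cH_\vk g=\cH_0p-(c_0\ell-1)\mu+O(\vk^2\norm g)$. Therefore
\[
\langle\cH_\vk g,\cH_\vk^2g\rangle\ge c\norm p^2-C\vk\cN_\vk,\qquad
-\langle g,\cH_\vk g\rangle\ge c|\mu|^2-C\norm p^2-C\vk^2\norm g^2 .
\]
The frequencies $1\le|\xi|\le2$ give $\vk^2|\eta|^2\lesssim\cD_\vk+\vk^2(|\mu|^2+\norm p^2)$. This proves \eqref{eq:co2} for every sufficiently small $c$.

For $\vk\ge\vk_0$ and any $\lambda>0$, comparison of symbols gives $\norm{k_\vk*(g\fm)}^2\le\lambda\norm g^2+C_\lambda\cD_\vk$. Both claims then follow from $U\,d\fm\ge c|d\fm|$.
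\end{proof}

\subsection{The long-wave system}
Put
\begin{equation}\label{eq:param}
\delta=\eps^2,\qquad\alpha=\delta^{1/b},\qquad \sA=\mathrm e^{\sqrt\Lambda},\qquad\nu=\sA^{-3},\qquad\tau_0=\Lambda^2/\nu .
\end{equation}
Thus $\sA,\tau_0\preceq1$ and $\ell(\alpha)\preceq\delta/\alpha$. We use three classes of families of functions of $(\tau,X,s)\in[-\tau_0,0]\times\R\times J$.
\begin{itemize}
\item $\mathcal W$ consists of those $f$ with $\norm{\mathrm e^{-\nu\tau}\partial^jf}_{L^2}\preceq1$ for each multi-index $j$.
\item $\mathcal Q$ consists of $q=\alpha^{-1}\eta+\mu e+p$ with $\eta,\mu,p\in\mathcal W$, where $\eta,\mu$ are independent of $s$ and $p$ has values in $\mathcal V$.
\item $\mathcal S$ consists of $(\delta/\alpha)f_0+\partial_Xg+\delta f_1$, where $f_0,g,f_1\in\mathcal W$ vanish near $\tau=-\tau_0$, $f_0$ is independent of $s$, and $\int g\,d\fm=0$.
\end{itemize}
Let $\kappa$ be dual to $X$, and define the Fourier multipliers
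\[
\mathsf a=\chi_0(\eps\kappa)\frac{\alpha\kappa}\delta\bigl(c_0\ell(\alpha|\kappa|)-1\bigr),\qquad
\mathsf c=\chi_0(\eps\kappa)\frac{\kappa}{c_0\alpha\delta}\langle1,\cH_{\alpha|\kappa|}1\rangle,\qquad
\gamma=\sqrt{\mathsf a\mathsf c}.
\]
The symbols $\mathsf a,\mathsf c$ and their local H\"older seminorms of order $b/2$ are $\preceq\langle\kappa\rangle^3$. For $0<|\kappa|\le1/\eps$ we have $|\kappa|^{1+b}\lesssim\gamma\lesssim(\Lambda+|\log|\kappa||)|\kappa|^{1+b}$ and $|\kappa^j\partial^j\gamma|\lesssim\gamma$. The model operator is
\begin{equation}\label{eq:model}
\cL_0q=\frac\delta\alpha(\eta_\tau-i\mathsf a\mu)+\delta(\mu_\tau+i\mathsf c\eta)\,e+\delta p_\tau+\cH_0p_X .
\end{equation}

\begin{lemma}\label{lem:model}
The operator $\cL_0$ has a linear right inverse $\cL_0^{-1}:\mathcal S\to\mathcal Q$.
\end{lemma}
\begin{proof}
Decompose the source by Lemma~\ref{lem:flat}(d). For $(\hat\eta,\hat\mu)$ we obtain a system with source in $\mathcal W$, whose matrix $\mathbf M$ satisfies $\mathbf M^2=\gamma^2I$. If $\gamma\le\nu$, solve forward from $-\tau_0$; the propagator is bounded by $(1+\tau|\mathbf M|)\mathrm e^{\nu\tau}$. If $\gamma>\nu$, use the projections $\frac12(I\pm\mathbf M/\gamma)$. Solve the stable part forward from $-\tau_0$ and the unstable part backward from $0$. The weighted norm increases by a factor $\preceq\langle\kappa\rangle^3$. Time derivatives are given by the equation.

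The remaining equation is $\delta p_\tau+\cH_0p_X=g_X+\delta f$, where $g,f\in\mathcal W$ have values in $\mathcal V$. Subtracting $\cH_0^{-1}g$ from $p$, we may assume $g=0$. We solve forward in time. Extend $f$ past $\tau=0$ by a fixed extension operator and take the Laplace transform on $\operatorname{Re}\lambda=\nu$. On $\mathcal V$, the operator $\cH_0$ is self-adjoint for the equivalent scalar product $\langle\cdot,\cH_0\,\cdot\rangle$. Hence $\norm{\hat p}\lesssim\nu^{-1}\norm{\hat f}$. On all of $J$,
\[
\hat p=\frac{\delta\hat f+i\kappa\,k_0*(\hat p\,\fm)}{\delta\lambda+i\kappa U(s)},\qquad
|\delta\lambda+i\kappa U(s)|\gtrsim\frac{\nu(\delta+|\kappa|)}{\langle\lambda\rangle}.
\]
Each use of this formula gains $2-\beta$ derivatives in $s$, at the cost of a power of $\langle\lambda\rangle/\nu$. Thus $p\in\mathcal W$.
\end{proof}

\subsection{Choice of the wave and persistence of the neck}
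Let $L=\Lambda^7$. Choose a smooth odd $W_0$, nonnegative on $\R_+$, such that:
\begin{itemize}
\item $W_0=X$ on $[0,1]$, and $W_0$ is a fixed function on $[1,2]$ with $0\le W_0'\le1$;
\item $W_0$ is constant on $[2,L]$ and vanishes beyond $2L$;
\item $|\partial^jW_0|\lesssim L^{-j}$ on $[L,2L]$.
\end{itemize}
With $\st=\sA\tau$, define
\begin{equation}\label{eq:wave0}
\widehat W(\st)=\mathrm e^{\gamma\tau}\bigl(\chi_0(\kappa/\sA)-\chi_0(\sA\kappa)\bigr)\widehat W_0,\qquad
c_1U'(0)\,\partial_X\mu_0=\sA^2W,\qquad\hat\eta_0=\frac{i\mathsf a}\gamma\hat\mu_0 .
\end{equation}
Since $\gamma\ge\nu$ for $1/\sA\le|\kappa|\le2\sA$, the function $q_0=\alpha^{-1}\eta_0+\mu_0e$ belongs to $\mathcal Q$, and $\cL_0q_0=0$. Moreover,
\begin{equation}\label{eq:W}
\norm{W-W_0}_{C^1}\le\sA^{-1/3}\ \text{ for }|\st|\le\sA^{1/10},\qquad
|\partial_X^jW|\le\Lambda^C\langle X\rangle^{-2-j}\ \text{ for }\st\le0,\ j=0,1 .
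\end{equation}
The first bound follows from the $L^1$ norm of the Fourier transform. The second follows from a dyadic decomposition, $\widehat W_0(0)=0$, and the symbol bounds for $\gamma$.

\begin{lemma}\label{lem:neck}
On $-\sA\tau_0\le\st\le0$ consider
\begin{equation}\label{eq:newton}
\dot X=\sv+\tO(\eps),\qquad\dot\sv=W(\st,X)+\tO(\eps),
\end{equation}
where the errors are bounded in $C^1_{X,\sv}$ on every region $|X|+|\sv|\preceq1$. Let $\st_1=-2\Lambda^3$. There is a trajectory, with $|X|+|\sv|\preceq1$, that has the following properties.
\begin{itemize}
\item[(a)] Its linearized flow is $\preceq1$ between any two times before $\st_1$.
\item[(b)] Take any trajectory within distance one of it at time $\st_1$, and a tangent vector of slope $m=d\sv/dX\in[\frac12,2]$ at that time. On $[\st_1,0]$ we have $|X|\le L$, $\frac15\Lambda^{-3}\le m\le3$ and $|\dot m|\lesssim1$.
\item[(c)] Along the distinguished trajectory, $\int_{\st_1}^0m\,d\st\ge\frac32\Lambda^3$.
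\end{itemize}
\end{lemma}
\begin{proof}
Start at time $\st_1$ from $(X,\sv)=(\lambda-\frac12,\lambda+\frac12)$, with $|\lambda|\le\frac1{10}$. While $|X|\le1$ we have $\frac d{d\st}(X\pm\sv)=\pm(X\pm\sv)+o(1)$. The values of $\lambda$ for which the trajectory leaves $|X+\sv|\le\frac15$ upward, or downward, form disjoint nonempty open sets. Some $\lambda$ is in neither, and its trajectory stays in $|X|<1$ until time $0$.

In (b), $|X|\lesssim\Lambda^6$ because $W_0$ is bounded. Hence $\dot m=W_0'(X)-m^2+O(\sA^{-1/3})$ with $0\le W_0'\le1$, and comparison gives (b). On the distinguished trajectory $W_0'=1$, which gives (c).

Now follow this trajectory backward, and let $T=\st_1-\st$. As long as $\sv\ge\frac14$, we have $X\le-\frac14(1+T)$. So \eqref{eq:W} gives
\[
\int\bigl(|W-W_0|+(1+T)|W_X-W_0'|\bigr)\,dT=o(1).
\]
Since $W_0\le0$ for $X<0$, the bound $\sv\ge\frac14$ persists. The particle crosses $[-2,0]$ in time $O(1)$. It crosses $[-2L,-L]$ before $T=C\sqrt L$, and there $|W_0'|\lesssim1/L$. Thus $\int(1+T)|W_X|\,dT\lesssim1$, and solutions of the linearized equation grow at most linearly in $T$. The terms $\tO(\eps)$ do not affect this, since $T\preceq1$.
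\end{proof}

\section{The main iterative theorem}\label{sec:iter}

\subsection{The iterative perturbation theorem}
For a material graph $y=Y_0(t,x)$ of a velocity field $u$, we write
\[
v=u_1(t,x,Y_0),\qquad D=\partial_t+v\partial_x,\qquad\sigma=v_x,\qquad\Omega=\partial_yu_1(t,x,Y_0).
\]
A \emph{$(\Lambda,P)$-channel} of a solution on $[0,t_*]$ is a material curve $\Gamma(t)$, together with a time $t_1\in[0,t_*)$, that satisfies the following conditions.
\begin{itemize}
\item $\Gamma(t_1)$ is a straight segment of length at least $1/P$, and $\Gamma(t)$ has length at most one for $t\ge t_1$.
\item $\operatorname{dist}(\Gamma(0),\Sigma)\ge1/P$, and $|\nabla\Phi(t)|\le P$ on $\Gamma(0)$ for $t\le t_1$.
\item There is $\sigma_0\ge1/P$, with $\sigma_0(t_*-t_1)\le1$, such that the following holds in every positively oriented orthonormal frame whose first axis is tangent to some $\Gamma(t)$, $t\ge t_1$. For all $t\in[t_1,t_*]$ the curve is a graph, and
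\end{itemize}
\begin{equation}\label{eq:channel}
\sigma_0\le\sigma\le\Lambda^2\sigma_0,\qquad|Y_{0,x}|+\frac{|DY_{0,x}|}{\sigma_0}\le\Lambda^{-12},\qquad\Omega\ge\frac1P,\qquad|D\log\Omega|\le\frac{\beta\sigma_0}4 .
\end{equation}

A solution on $[0,t_*]$ is an \emph{$(M,\eps)$-stage} if, with the constants $K_m=K_m(M)$ of the next theorem:
\begin{itemize}
\item[(i)] it is $\eps^{-K_0}$-admissible, $|\theta|_m\le\eps^{-K_m}$ for all $m$, and $\norm{\nabla u(t_*)}_{L^\infty}\ge1/\eps$;
\item[(ii)] it has a $(\Lambda^2,\eps^{-K_0})$-channel with $t_1>0$, and the tangent at the midpoint of $\Gamma(t_1)$ is stretched by at least $\exp(\Lambda^3)$ between $t_1$ and $t_*$.
\end{itemize}

Consider a family of $P$-admissible solutions $\bar\theta$, with $P\preceq1$ and $|\bar\theta|_m\preceq1$ for each $m$. Assume that each has a $(\Lambda,P)$-channel with $t_*-t_1\ge1/P$. Bars will denote the quantities of this background. Fix a point $x_*$ of $\Gamma(t_*)$ and use the frame tangent to the curve there.

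Let the width $\bar w>0$ solve $\bar w_t+(\bar v\bar w)_x=0$ on $[t_1,t_*]$, and put $w_*=\bar w(t_*,x_*)$. We assume that
\begin{equation}\label{eq:width}
\begin{gathered}
\partial_x^j\log\bar w(t_1)\preceq1\ \text{ for each }j,\qquad\bar w(t_1)\le\eps^{10},\ \text{ with equality if }t_1>0,\\
\tfrac12\eps^M\le w_*\le2\eps^M,\qquad\bar w\ge w_*/4,\\
\bar w\ge\eps^{11}\ \text{ on the characteristics starting within $1/P$ of the ends of }\Gamma(t_1).
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:step}
There is $M_0$ such that for each $M\ge M_0$ there are constants $K_m(M)$ with the following property. Under the preceding hypotheses, for small $\eps$, there is an $(M,\eps)$-stage $\theta^+$ on $[0,t_*]$. If $t_1>0$, then
\[
\norm{\theta^+(0)-\bar\theta(0)}_{H^k}\le\eps\qquad\text{for }k\le\beta M/20,
\]
and $\supp\theta^+(0)\cup\Gamma^+(0)$ lies within $1/P$ of $\supp\bar\theta(0)\cup\Gamma(0)$. The threshold for $\eps$ depends only on $M$ and on the rates $o(1)$ in the hypotheses.
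\end{theorem}

The proof occupies the rest of this section. With the parameters \eqref{eq:param}, put
\begin{equation}\label{eq:ha}
h=\frac1{\eps\alpha\delta},\qquad a=hw_*^\beta .
\end{equation}
A quantity is \emph{negligible} if it is $\preceq\eps^{cM-C}$, with $c,C>0$ depending only on $\beta$. We take $M_0$ so large that the negligible quantities below are smaller than all the fixed powers of $\eps$ with which they are compared. The integer $N$ is the order of approximation, and is chosen last. In bounds written as $\eps^{-C}$ or $\eps^{N-C}$, the constant may depend on $M$ and on the number of derivatives, but never on $N$.

\subsection{The approximate solution}
Split $G=G^{\rm near}+G^{\rm far}$, with $G^{\rm near}=\chi_0(x/\eps)G$, and split $\cT$ accordingly. The far kernel is smooth. We write $f=O_s(A)$ if each derivative of $f$ formed from $\eps\partial_t$, $\eps\partial_x$, and $\eps\partial_y$ or $\partial_s$, is $\preceq A$.

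We first prescribe a divergence-free field $\mathbf e=O_s(a^{1/2})$, and construct a filament $\theta^n$ transported, to order $N$, by
\begin{equation}\label{eq:ue}
u^e+\cT^{\rm near}\theta^n,\qquad u^e=\bar u+\mathbf e .
\end{equation}
Afterwards we choose $\mathbf e$.

All constructions in this subsection can be differentiated with respect to auxiliary parameters in $[0,1]$, with the same bounds. We use this as follows. Suppose a construction maps families of size $1$ to families of size $\eps$. Applying it to $f_0+\lambda\eps^{-j}(f_1-f_0)$ shows that
\begin{equation}\label{eq:lip}
\text{inputs that differ by $\eps^j$ have outputs that differ by $\eps^{j+1}$.}
\end{equation}

\subsubsection{The stretched filament}
Shorten $\Gamma(t_1)$ by $1/(4P)$ at each end and move it with $u^e$. From now on, $Y_0,v,D,\sigma,\Omega$ refer to this curve and to $u^e$. Let $Dw=-\sigma w$, with $w(t_1)=\bar w(t_1)$, and put $s=(y-Y_0)/w$.

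\begin{lemma}\label{lem:slow}
All derivatives of $\bar Y_{0,x}$, $\bar v$ and $\log\bar w$ are $\preceq1$. The differences $Y_0-\bar Y_0$ and $\log(w/\bar w)$ are negligible in the sense of $O_s$.

There are smooth functions $\varphi^{\rm sl},\chi$, defined for $0\le t\le t_*$ on the image of $\{t=t_1,|s|\le2\}$ under the flow of $u^e$, with the following properties. Put $\theta^{\rm sl}=a\chi F(\varphi^{\rm sl})$. Both functions are transported by $u^e+\cT^{\rm near}\theta^{\rm sl}$, up to errors $\eps^{N-C}$ in each $C^m$. For $t\ge t_1$,
\[
\varphi^{\rm sl}=s+O_s(\eps^{9}),\qquad\chi=O_s(1),\qquad\chi=1\ \text{ where }w\le\eps^{12}.
\]
If $t_1>0$, then $\norm{\theta^{\rm sl}(t)}_{C^k}\preceq a\eps^{-10k}$ for $t\le t_1$.
\end{lemma}
\begin{proof}
A material graph for the stream function $\psi$ solves
\begin{equation}\label{eq:contour}
Y_t+\partial_x[\psi(x,Y)]=0 .
\end{equation}
For $j\ge2$, it follows that $(\bar D+(j+1)\bar\sigma)\partial_x^j\bar Y_0$ is a polynomial in lower derivatives, with coefficients $\preceq1$. Similarly, $(\bar D+j\bar\sigma)\partial_x^j\log\bar w$ involves only lower derivatives of $\log\bar w$ and derivatives of $\bar v$. Since $\bar\sigma>0$, integration along characteristics proves the first claim by induction. Time derivatives are given by the equations.

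The difference $Y_0-\bar Y_0$ solves a conservation law with speed $\bar v+\tO(Y_0-\bar Y_0)$ and negligible source. A bootstrap in $C^2$ and the same induction give its bounds, and then those of $\log(w/\bar w)$. The characteristics stay inside the unperturbed curve because $\bar\sigma>0$. In particular \eqref{eq:channel} holds for $Y_0$ up to negligible errors. Near the ends the stretching is at most $1/\eps$, so the characteristics there move by a negligible amount. Those on which $w$ falls below $\eps^{12}$ therefore start at distance at least $0.9/P$ from the ends of $\Gamma(t_1)$.

At time $t_1$ prescribe $\varphi=s$. Prescribe $\chi$ as a cutoff in $x$, vanishing within $1/(3P)$ of the ends and equal to one beyond distance $1/(2P)$. With these data, and $\theta^{-1}=0$, iterate
\[
(\partial_t+u^e\cdot\nabla)(\varphi^j,\chi^j)=-\cT^{\rm near}\theta^{j-1}\cdot\nabla(\varphi^{j-1},\chi^{j-1}),\qquad\theta^j=a\chi^jF(\varphi^j).
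\]
For $t\ge t_1$, Taylor's formula and incompressibility give
\[
\partial_t+u^e\cdot\nabla=D+wO_s(1)\partial_x+wO_s(1)\partial_s
\]
in the coordinates $(x,s)$. Since $\sigma>0$, solving this transport equation preserves the classes $O_s$. In the integral for $G^{\rm near}*\theta^j$, substitute $x'=x+x_1$ and $s'=s+s_1$. The distance becomes $|(x_1,mx_1+w's_1)|$, where the mean slope $m$ is small and $O_s(1)$. Differentiation under the integral gives
\[
G^{\rm near}*\theta^j=a\,w^{2-\max(\beta,1)}O_s(1).
\]
The coordinates have Jacobian $w$, so $\cT^{\rm near}\theta^j\cdot\nabla$ is a negligible combination of $\eps\partial_x$ and $\partial_s$.

For $t\le t_1$, use the labels of $u^e$. Its flow has gradient $\preceq1$ near the segment. The same argument applies in the class defined by $\eps\partial_t$ and $\eps^{10}\nabla$, and each step gains $a\eps^{-20}$. So each iteration reduces the error by a negligible factor, and we stop after $N$ steps. All $\chi^j$ equal one, or zero, on the trajectories of $u^e$ that start where the datum is locally one, or zero. This gives the claim on $\chi$.
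\end{proof}

\subsubsection{The wave}
Let $x_*(t)$ be the characteristic of $v$ ending at $x_*$. Introduce
\[
\tau=\frac{t-t_*}\eps,\qquad X=\frac\alpha{w_*^2}\int_{x_*(t)}^xw\,dx',\qquad\text{so that}\quad DX=0 .
\]
We work in the zone $|\tau|\le\tau_0$, $|x-x_*(t)|\lesssim\eps$. There $\chi=1$, $w/w_*=1+\tO(\eps)$ and $Y_{0,x}=\tO(\eps)$. Let $y=Y^{\rm sl}(t,x,s)$ be the level line $\varphi^{\rm sl}=s$. From now on $s$ denotes the level. We look for level lines
\begin{equation}\label{eq:Y}
Y=Y^{\rm sl}+w\delta^2q,\qquad q=\alpha^{-1}\eta+\pi\in\mathcal Q,\qquad\pi=\mu e+p .
\end{equation}
Here $\pi$ is extended smoothly to $|s|\le3/2$, with $\pi=0$ for $|s|\le1/2$. These lines define $\varphi$, and we put $\theta^n=a\chi F(\varphi)$ and $Z=(x,Y)$. Then
\begin{equation}\label{eq:u1}
(\cT^{\rm near}\theta^n)_1=a\iint\chi_0\Bigl(\frac{x-x'}\eps\Bigr)|Z-Z'|^{-\beta}dx'd\fm' .
\end{equation}

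We need a class of kernels. Let $\hx$ be a coordinate along the filament, and put $z=\hx'-\hx$ and $d=|(z,s'-s)|$. A symmetric kernel $E(\hx,s,\hx',s')$ has \emph{size $\iota$} if
\begin{equation}\label{eq:size}
|E|\le\iota d^{-\beta},\qquad|\nabla^i\nabla'^jE|\le\iota|z|^{-\beta-i-j}\quad\text{for }|z|\ge1,\ i,j\le1 .
\end{equation}
Here $\nabla$ and $\nabla'$ are the gradients in $(\hx,s)$ and $(\hx',s')$. For example, let $\Xi$ be antisymmetric, with $|\Xi|\le\iota d$, $|\nabla\Xi|\le\iota$ and $|\nabla\nabla'\Xi|\le\iota/d$, and let $\iota$ be small. Then $|(z,s'-s)+\Xi|^{-\beta}-d^{-\beta}$ has size $C\iota$. For any kernel we write
\[
\cH[E]g=\iint E\,(g-g')\,d\hx'd\fm'.
\]

\begin{lemma}\label{lem:wave}
There is $q\in\mathcal Q$, supported in the above zone and vanishing near $\tau=-\tau_0$, such that $\theta^n$ is transported by \eqref{eq:ue} up to an error $\eps^{N-C}$ in each $C^m$. The same holds for $\varphi$ on $\{\varphi\in J\}$. On $|X|\le1/\eps$, the components of $q-q_0$ are $\tO(\eps)$, with all derivatives.
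\end{lemma}
\begin{proof}
Take $\hx=X/\alpha$. Subtract \eqref{eq:contour} for $Y^{\rm sl}$ from the same expression for $Y$, and use \eqref{eq:u1} and \eqref{eq:ha}. The difference is $(w\delta/\eps)\cR(q)$, where
\begin{equation}\label{eq:R}
\begin{gathered}
\cR(q)=\delta q_\tau+\partial_X\mathcal F,\\
\mathcal F=\int_0^1\Bigl\{\frac{w\,(u_1^e-v)}{hw_*^2}\,q+\iint\tilde K\Bigl(\frac w{w'}q-q'\Bigr)dz\,d\fm'\Bigr\}d\lambda .
\end{gathered}
\end{equation}
Here $\tilde K=\chi_0((x-x')/\eps)\,w_*^\beta|Z-Z'|^{-\beta}$, and $u_1^e$ and $Z$ are evaluated on $Y^{\rm sl}+\lambda w\delta^2q$. We claim that, for $q\in\mathcal Q$ with the stated support,
\begin{equation}\label{eq:gain}
\cR(q)-\cL_0q\in\eps\mathcal S .
\end{equation}

\emph{The ambient term.} Up to negligible errors, the first term of $\mathcal F$ is
\[
\eps\alpha\delta\,\Omega\,(w/w_*)^2\,\bigl(s+\lambda\delta^2q+O_s(\eps^9)\bigr)\,q .
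\]
Its part quadratic in $\eta$ is independent of $s$ and has size $\eps\delta^3/\alpha$. The rest has size $\eps\delta$. Both are allowed in \eqref{eq:gain}. We may also replace $w/w'$ by one, with negligible error. Indeed $|w/w'-1|\preceq w_*|z|$, and $\int\tilde K\,d\fm'=\tO(|z|^{-1-\beta})$ for $|z|\ge1$, because $\fm$ has mass zero.

\emph{The flat kernel.} Write $\tilde K=\chi_0d^{-\beta}+E$. Removing the cutoff from the first term changes $\partial_X\mathcal F$ negligibly, since the derivative can be put on the kernel, and $|z|\gtrsim\eps/w_*$ there. What is left is the multiplier $\cH_{\alpha|\kappa|}$. By \eqref{eq:expand} and \eqref{eq:model}, its contribution to $\cR-\cL_0$ is the $X$-derivative of
\[
\alpha^{-1}\bigl(\cH_{\alpha|\kappa|}1-c_0^{-1}\langle1,\cH_{\alpha|\kappa|}1\rangle e\bigr)\eta+\tO(\alpha\delta).
\]
The first term has size $\delta$ and mass zero. The frequencies $|\kappa|\ge1/\eps$ contribute less than any power of $\eps$. So this contribution lies in $\eps\mathcal S$.

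\emph{The kernel $E$.} The function $\Xi=(Z'-Z)/w_*-(z,s'-s)$ is an increment of a function whose gradient is $\tO(\eps)$, with all derivatives in $(\tau,X,s)$. So $E$ has size $\tO(\eps)$. The same holds after applying $\partial_\tau$ and $\partial_X+\partial_{X'}$. For $|z|\ge1$, higher $s$-derivatives obey the bounds of the first. For $|z|\le2$ we use $\partial_s+\partial_{s'}$ and move the other derivative onto $F'$. It therefore suffices to estimate undifferentiated terms. Each contains a factor from $\mathcal W$, which carries the weighted $L^2$ norm. We split the ranges of $z$ smoothly.

The range $|z|\le2$ contributes $\tO(\eps)$ to $\cH[E]q$. For $|z|\ge1$, \eqref{eq:size} gives
\begin{equation}\label{eq:farE}
\int E(q-q')\,d\fm'=\frac{\eta-\eta'}\alpha\int E|_{s=0}\,d\fm'-c_0\mu'E|_{s=s'=0}+\tO(\eps|z|^{-1-\beta}).
\end{equation}
The first two terms are independent of $s$. Note that
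\begin{equation}\label{eq:int}
\int_1^\infty\min(\alpha z,1)\,z^{-1-\beta}dz\preceq\delta .
\end{equation}
Thus the first term integrates to $\tO(\eps\delta/\alpha)$. So does the second over $|z|\le2/\alpha$. For $|z|\ge1/\alpha$, we let $\partial_X$ fall on $E$ at fixed $X'$. This gains $(\alpha|z|)^{-1}$ and gives the same bound. The last term of \eqref{eq:farE} integrates to $\tO(\eps)$.

It remains to bound the mass. We have $\int\cH[E]q\,d\fm=\int\mathcal A(X,X+\alpha z)\,dz$, where $\mathcal A=\iint E(q-q')\,d\fm\,d\fm'$ is antisymmetric. By \eqref{eq:farE}, $\mathcal A=\tO(\eps|z|^{-1-\beta})$ for $|z|\ge1$. Therefore the mass equals
\[
\frac12\int\bigl[\mathcal A(X,X+\alpha z)-\mathcal A(X-\alpha z,X)\bigr]dz=\tO(\eps\delta),
\]
by \eqref{eq:int}. This proves \eqref{eq:gain}.

\emph{Iteration.} Let
\[
\zeta_j=\chi_0\bigl(10^{-j}w_*X/(\alpha\eps)\bigr)\bigl(1-\chi_0(\tau+\tau_0)\bigr),\qquad q^0=\zeta_0q_0 .
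\]
The errors due to the time factor are supported where $\mathrm e^{\nu\tau}\lesssim\mathrm e^{-\Lambda^2}$. They are smaller than any power of $\eps$, and we discard them. Commutators of the space factor with $\cL_0$ are negligible, by the H\"older bounds for $\mathsf a,\mathsf c$. Let $f^j$ be $\cR(q^j)$ without the discarded errors, and put
\[
q^{j+1}=q^j-\zeta_{j+1}\cL_0^{-1}f^j .
\]
The space factor of $\zeta_{j+1}$ is one on $\supp f^j$. By \eqref{eq:gain}, \eqref{eq:lip} and Lemma~\ref{lem:model}, we get $f^j\in\eps^{j+1}\mathcal S$. We take $q=q^N$.
\end{proof}

We record one more estimate. Compare \eqref{eq:u1} with the straight strip that has slope $Y_{0,x}(t,x)$ and width $w(t,x)$. The kernels differ by relative size $\tO(\delta^2+w_*|z|)$, and integration against $\fm$ gives the decay $|z|^{-1-\beta}$. Hence, in the wave zone and with all derivatives in $(\tau,X,s)$,
\begin{equation}\label{eq:tangential}
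(\cT^{\rm near}\theta^n)_1=aw^{1-\beta}\bigl[(1+Y_{0,x}^2)^{\beta/2-1}U(s)+\tO(\delta^2)\bigr].
\end{equation}

\subsubsection{The response of the background}
The filament stays at distance at least $P^{-C}$ from $\bar\Phi(\bar\Sigma)$. We apply Lemma~\ref{lem:inverse} to $\bar\theta$ with a power of $P$ in place of $P$, so that the filament also stays away from $\bar\Phi(\cO)$. Near that set, $\cT\theta^n$ agrees with the divergence-free field $\mathbf f$ obtained by smoothing $G$ at a scale $P^{-C}$.

Write these convolutions in the coordinates used above, with the wave as an integral over the region between $Y^{\rm sl}$ and $Y$. We find that $(\eps\partial_t)^i\mathbf f$ is $\preceq a$ in each $H^m$, and that $\cT^{\rm far}\theta^n=O_s(a\eps^{-3})$. With the right inverse of Lemma~\ref{lem:inverse}, solve
\[
\bar\cL r_{j+1}=-\mathbf f\cdot\nabla(\bar\theta+r_j)-\cT r_j\cdot\nabla r_j,\qquad r_0=0 .
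\]
All iterates are supported in $\bar\Phi(\supp\chi_\Sigma)$ and satisfy the same bounds as $\mathbf f$. Each step gains a factor $\preceq a$. Put $\theta^o=\bar\theta+r_N$.

We have defined a map
\[
\mathbf e\mapsto\cT^{\rm far}\theta^n+\cT r_N
\]
from $O_s(a^{1/2})$ into $O_s(a\eps^{-3})$. By \eqref{eq:lip}, $N$ iterations from $\mathbf e=0$ give a fixed point up to $O_s(\eps^N)$. For this $\mathbf e$, put $\theta^a=\theta^o+\theta^n$ and $u=\cT\theta^a$. For each $m$,
\begin{equation}\label{eq:approx}
|\theta^a|_m+|\partial_t\theta^a|_m\le\eps^{-C},\qquad|\cE[\theta^a]|_m\le\eps^{N-C}.
\end{equation}

\subsection{The linearized equation}
\begin{proposition}\label{prop:adm}
For large $N$, the function $\theta^a$ is $\eps^{-C}$-admissible.
\end{proposition}

Put
\[
H=aw^{-\beta}\lesssim h,\qquad R_0=h^{5/b},\qquad R=R_0\,\mathrm e^{\sigma_0(t-t_1)}\asymp R_0 .
\]
Define the negligible width $w^\sharp$ by $a(w^\sharp)^{-\beta}=1/R_0$. For a function $g(\hx,s)$, let $\norm g$ now be the norm of $L^2(d\hx\,|d\fm|)$. Let $\cN(g)$ and $\cD(g)$ be the integrals of $\cN_\vk$ and $\cD_\vk$ over the frequency $\kappa$ dual to $\hx$, with $\vk=(\kappa^2+R^{-2})^{1/2}$.

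Write $\Delta_y$ for the increment by $y$ in $\hx$, and put $\mu=\int g\,d\fm$. Plancherel's theorem and a decomposition into $O(\Lambda)$ dyadic frequency ranges give
\begin{gather}
\norm{\Delta_y\bar g}\lesssim\langle y\rangle^{1-\varrho}\cN^{1/2},\label{eq:incr}\\
\Bigl|\int\mu f\,d\hx\Bigr|\lesssim\Lambda\,\cN^{1/2}\,[f],\qquad[f]=\sup_y\langle y\rangle^{-\varrho}\norm{\Delta_yf}+R^{-\varrho}\norm f .\label{eq:dual}
\end{gather}

\begin{lemma}\label{lem:error}
Suppose that $E$ satisfies \eqref{eq:size} with an additional factor $\mathrm e^{-d/2R}$ on the right. Then
\[
|\langle g,\cH[E]g\rangle|\lesssim\iota\Lambda^2\cN(g).
\]
If $\beta>1$, we also have $\norm{\cH[E]g}\lesssim\iota\,\cN(g)^{1/2}$.
\end{lemma}
\begin{proof}
The form is $\frac12\int E\,(g-g')^2$, integrated in both sets of variables. The range $|z|\le2$ is bounded by \eqref{eq:incr}. For $|z|\ge1$, write
\[
E=E_0+E_1(s')+\tilde E_1(s)+E_2,\qquad E_0=E|_{s=s'=0},\qquad E_1=E|_{s=0}-E_0,
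\]
where $\tilde E_1$ is symmetric to $E_1$. Then $|E_1|\lesssim\iota|z|^{-1-\beta}$ and $|E_2|\lesssim\iota|z|^{-2-\beta}$. By \eqref{eq:incr}, the part $E_2$ contributes $O(\iota\Lambda\cN)$. Since $\fm$ has mass zero, the other parts reduce, up to $O(\iota\norm{g^\perp}^2)$, to multiples of $\int\mu f_0$ and $\int\mu f_1$, where
\[
f_0=\int E_0\,\mu'\,d\hx',\qquad f_1=\iint E_1\,(\bar g-\bar g')\,d\hx'd\fm' .
\]
Localize smoothly to $|z|\asymp L$. In $f_0$, split $\mu'$ at frequency $1/L$ and integrate the high part by parts. For $L\le R$ this gives
\[
\norm{f_0}+L\norm{\partial_{\hx}f_0}\lesssim\iota L^{1-b}L^{-\varrho}\cN^{1/2}=\iota L^\varrho\cN^{1/2}.
\]
By \eqref{eq:incr}, we also have $\norm{f_1}\lesssim\iota L^\varrho\cN^{1/2}$ and, for $|y|\le L$,
\[
\norm{\Delta_yf_1}\lesssim\iota\bigl(|y|L^{\varrho-1}+L^{-b}\langle y\rangle^{1-\varrho}\bigr)\cN^{1/2}\lesssim\iota\langle y\rangle^\varrho\cN^{1/2}.
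\]
Thus $[f_0]+[f_1]\lesssim\iota\cN^{1/2}$. Apply \eqref{eq:dual} and sum over dyadic $L$, using the exponential decay for $L>R$.

For $\beta>1$, apply Schur's test to $g^\perp$. For $\bar g$, use \eqref{eq:incr} and $|\int E\,d\fm'|\lesssim\iota|z|^{-1-\beta}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adm}]
\emph{Regularity.} Near $\supp\nabla\theta^o$, the field $u$ is a negligible perturbation of $\bar u$. For $t\le t_1$ the same is true near the filament. For $t\ge t_1$, use the coordinates $(x,\varphi)$ on $\supp\nabla\theta^n$. The coordinate $\varphi$ is conserved up to $\eps^{N-C}$. By Lemma~\ref{lem:slow}, \eqref{eq:tangential} and $h\alpha\delta^2=\eps$,
\begin{equation}\label{eq:stretch}
\partial_x[u_1(x,Y)]=\sigma+\tO(\eps),\qquad D_t\log w=-\sigma+\tO(\eps)<0 .
\end{equation}
So the linearized flow is triangular up to $\eps^{N-C}$, with diagonal entries bounded by ratios of widths. Hence $\theta^a$ is $\eps^{-C}$-regular. It remains to verify the hypothesis of Lemma~\ref{lem:prop}(c).

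\medskip\noindent\emph{Splitting the perturbation.}
We replace $\theta^o,\varphi,\chi$ by functions that are exactly transported by $u$ near $\Phi(\Sigma)$. This changes them by $\eps^{N-C}$ in each $C^m$. For $r$ supported in $\Phi(\cO)$, put
\[
\fd=\fd_2(r)+\eps^{N-C}|r|_2 .
\]
By Lemma~\ref{lem:prop}(b), it suffices to prove $\norm r_0\le\eps^{-C}\fd$. Write $r=r^f+r^o+r^n$, where
\[
D_tr^o=-\nabla\theta^o\cdot\cT r,\qquad D_tr^n=-\nabla\theta^n\cdot\cT r,\qquad r^o(0)=r^n(0)=0 .
\]
Then $|r^f|_1\le\eps^{-C}\fd$. The functions $r^o$ and $r^n$ have disjoint supports, so their values at $t_*$ are bounded in $L^2$ by $\eps^{-C}\fd$.

Where $\chi=1$, define $\zeta=Y_s\tilde\zeta$, with $D_t\tilde\zeta=\nabla\varphi\cdot\cT r$ and $\tilde\zeta(0)=0$. Then
\begin{equation}\label{eq:zeta}
r^n\,d\mathbf x=a\zeta\,dx\,d\fm,\qquad\zeta_t+\partial_x\bigl[u_1\zeta+(G*r)(x,Y)\bigr]=0 .
\end{equation}
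Put $\omega=\chi_0(w/w^\sharp)$, $g=a\omega\zeta$, and $d\hx=dx/w$. Then $g(t_1)=0$. Let $V=1+w/w^\sharp$, with $w=\eps^{10}$ before $t_1$. Define
\[
\mathsf N^2=\int_0^{t_*}\!\!\int V(r^n)^2\,d\mathbf x\,dt+\int_{t_1}^{t_*}\norm g^2dt,\qquad
\mathsf E=h^{-2}\mathsf N^2+\eps^{-C}\fd\,(\mathsf N+\fd).
\]
Below, ``error'' means a term whose absolute value has time integral $\preceq\mathsf E$.

By Cauchy--Schwarz, $\norm{r^n}_{L^2_tL^1}\preceq(w^\sharp)^{1/2}\mathsf N$. Apply \eqref{eq:obs} to $r^o$, using Lemma~\ref{lem:inverse} and the remark after it. This gives
\begin{equation}\label{eq:ro}
\norm{r^o}_0\preceq(w^\sharp)^{1/2}\mathsf N+\eps^{-C}\fd .
\end{equation}
The field $\cT r^o+\cT^{\rm far}r^n$ obeys the same bound in $L^2_tL^\infty$ on the filament, up to a factor $\eps^{-3}$. On the other hand, the $L^2$ norm of $V^{1/2}a/w$ on the filament is $\preceq aw_*^{-1/2}$. Since $a(w^\sharp/w_*)^{1/2}$ is negligible, this field produces only errors in all the estimates below. So does $\cT r^f$.

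\medskip\noindent\emph{The thick part of the filament.}
Suppose that $|\mathbf b|+w|\nabla\mathbf b|\preceq Va/w$ on the filament. Formula \eqref{eq:comm} for $G^{\rm near}$ and Schur's test on the filament give
\begin{equation}\label{eq:passive}
\Bigl|\int r^n\,\mathbf b\cdot\cT^{\rm near}r^n\Bigr|\preceq\int_{\mathcal U}HV(r^n)^2,
\end{equation}
where $\mathcal U$ is the $2\eps$-neighborhood in $x$ of $\supp\mathbf b$. Before $t_1$, this holds with a negligible factor in place of $H$.

By \eqref{eq:stretch}, the weights $V_j=V(1-\chi_0(jw/w^\sharp))$ satisfy $D_tV_j\le0$. Differentiate $\int V_{16}(r^n)^2$ and use \eqref{eq:passive} with $\mathbf b=V_{16}\nabla\theta^n$. We get
\begin{equation}\label{eq:thick1}
\sup_t\int_{w\ge w^\sharp/8}V(r^n)^2\preceq R_0^{-1}\mathsf N^2+\eps^{-C}\fd(\mathsf N+\fd).
\end{equation}
Next differentiate $\int V_4\chi_2|F'|(a\tilde\zeta)^2$. Here $\chi_2$ is a transported cutoff supported in $\{\chi=1\}$, which at time $t_1$ equals one beyond distance $0.8/P$ from the ends. We use \eqref{eq:passive} with $\mathbf b=aV_4\chi_2\operatorname{sgn}(\varphi)\nabla\varphi$, the sign being smoothed outside $J$, and then \eqref{eq:thick1}. This gives
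\begin{equation}\label{eq:thick2}
\sup_t\int_{w^\sharp/2\le w\le4w^\sharp}(a\zeta)^2d\hx\,|d\fm|\preceq R_0^{-2}\mathsf N^2+\eps^{-C}\fd(\mathsf N+\fd).
\end{equation}

\medskip\noindent\emph{The Hamiltonian form.}
Let $K_R(d)=d^{-\beta}\Psi(d/R)$ be the radial kernel with symbol $c(R^{-2}+\kappa^2+\xi^2)^{\beta/2-1}$ and $\Psi(0)=1$. Here $\Psi(x)$ is a multiple of $x^{\beta/2}$ times the modified Bessel function of order $\beta/2$. So $\Psi-1=O(x^\beta)$ near zero and $\Psi=O(\mathrm e^{-x/2})$, and both bounds survive the application of $x\partial_x$. Put
\[
\hat K=\chi_0\Bigl(\frac{x-x'}\eps\Bigr)\Psi(d/R)\,\frac{(ww')^{\beta/2}}{|Z-Z'|^\beta}.
\]
Define $B$ and the symmetric operator $\cH$ by
\[
u_1(x,Y)-v=Hw\Bigl(B+\iint\hat K\,d\hx'd\fm'\Bigr),\qquad\cH=B+\cH[\hat K].
\]
By \eqref{eq:Y} and \eqref{eq:u1}, we have $B=B_1+B_2+B_3$, with
\[
B_1=\frac\Omega H\bigl(s+\tO(\eps)\bigr),\qquad B_2=\frac{\Omega\delta^2}{H\alpha}\,\eta,\qquad B_3=\tO(R^{-\beta}).
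\]
The two remainders keep their size under $D$ and $\partial_{\hx}$. Equation \eqref{eq:zeta} becomes
\begin{equation}\label{eq:ham}
(D+\sigma)g+H\partial_{\hx}\cH g=a\zeta D_t\omega+H\partial_{\hx}\phi_1+\cdots .
\end{equation}
The dots contain the fields treated after \eqref{eq:ro}, and negligible terms in which $\partial_{\hx}$ falls on $w$ or $\omega$. The function $\phi_1$ comes from the factor $1-\Psi$, and from the variation of $w$ and $\omega$ between $x$ and $x'$. Up to negligible terms, its kernel has gradient $\preceq d^{-1}(R+d)^{-\beta}$. So $\partial_{\hx}\phi_1$ and $\phi_1^\perp$ are $\preceq R^{-\beta}\mathsf N$ in space-time $L^2$.

Let
\[
Q=\langle g,\cH g\rangle,\qquad\cB=\int\frac\Omega H\,g^2\,d\hx\,|d\fm|,\qquad\text{so that}\quad\norm g^2\preceq h\cB .
\]
Along characteristics $D(d\hx)=2\sigma\,d\hx$, so $D+\sigma$ preserves the product. With $\dot\cH=[D+\sigma,\cH]$, we claim that
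\begin{equation}\label{eq:Qdot}
\frac{dQ}{dt}=\langle g,\dot\cH g\rangle+\text{errors}.
\end{equation}
Indeed, $\langle\cH g,H\partial_{\hx}\cH g\rangle$ is negligible after an integration by parts. The operator $\cH$ has norm $\preceq R_0$ and range $2\eps$ in $x$. So the term with $D_t\omega$ is an error, by \eqref{eq:thick2}.

For the term with $\phi_1$, write $\cH g=\cH'g+\phi_2$, where
\[
\phi_2=-\int(1-\chi_0(z))\hat K|_{s=s'=0}\,\mu'\,d\hx'
\]
is independent of $s$. We have $\norm{H\cH'g}+\norm{H\partial_{\hx}\phi_2}\preceq h\norm g$. Moreover, up to a negligible term,
\[
\langle\phi_2,H\partial_{\hx}\phi_1\rangle=-\langle H\partial_{\hx}\phi_2,\phi_1^\perp\rangle .
\]
Since $hR^{-\beta}\le h^{-4}$, this proves \eqref{eq:Qdot}.

\medskip\noindent\emph{Monotonicity.}
For a kernel $K$, put $\dot K=(D+D'+\sigma+\sigma')K$. Up to a negligible operator,
\[
\dot\cH=DB+\cH[\dot K_R]+\cH[\dot E],\qquad E=\hat K-\chi_0K_R .
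\]
By \eqref{eq:channel}, $\int DB_1\,g^2\,d\hx\,d\fm\le-c\sigma_0\cB$. Next, $(D+D')z=2\int_{\hx}^{\hx'}\sigma$. Hence, up to a negligible kernel,
\[
\dot K_R=(\sigma_0+\varsigma\varsigma')\,\partial_z(zK_R)+\sigma_0R\,\partial_RK_R,\qquad\varsigma=(2\sigma-\sigma_0)^{1/2}.
\]
The kernels $\partial_z(zK_R)$ and $R\partial_RK_R$ have the nonnegative symbols
\[
c(2-\beta)\kappa^2(\vk^2+\xi^2)^{\beta/2-2},\qquad c(2-\beta)R^{-2}(\vk^2+\xi^2)^{\beta/2-2}.
\]
Their integrals against $d\hx'd\fm'$ are $O(R^{-\beta})$. Therefore
\[
\langle g,\cH[\dot K_R]g\rangle\le-c\sigma_0\cD+\text{errors}.
\]

The kernel $E$ comes from $\Xi=(Z'-Z)/\sqrt{ww'}-(z,s'-s)$. By \eqref{eq:Y}, the functions $Y_x-Y_{0,x}$ and $Y_s/w-1$ are $\tO(\eps)$, together with their $D$-derivatives. So is $w'/w-1$ on the support. By \eqref{eq:channel}, Lemma~\ref{lem:error} applies to $E$ and to $\sigma_0^{-1}\dot E$, with $\iota\lesssim\Lambda^{-10}$.

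Finally, let $f$ be $B_2$ or $DB_2$. It is independent of $s$, and $|f|+\alpha^{-1}|\partial_{\hx}f|\preceq\delta^3$. We have
\[
\iint fg^2\,d\hx\,d\fm=2\int f\bar g\mu\,d\hx+\tO(\delta^3)\norm{g^\perp}^2 .
\]
Treating $|y|\le1/\alpha$ and $|y|\ge1/\alpha$ separately gives
\[
[f\bar g]\preceq\delta^3\bigl(\alpha^\varrho\norm g+\delta^{-1}\cN^{1/2}\bigr).
\]
Since $\alpha^{2\varrho}h=\eps^{-1}\delta^{-2}$, \eqref{eq:dual} bounds this contribution by $\tO(\eps)(\cB+\cN)$.

Altogether,
\[
\frac{dQ}{dt}\le-c\sigma_0(\cB+\cD)+C\sigma_0\Lambda^{-8}\cN+\text{errors}.
\]
We have $Q(t_1)=0$. At $t_*$, Cauchy--Schwarz and Lemma~\ref{lem:prop}(b) give
\[
\norm g^2\le\norm g_{L^2(d\hx\,ds)}\norm{gF'}_{L^2(d\hx\,ds)}\le\eps^{-C}\norm r_1\norm{r^n(t_*)}_{L^2}\le\eps^{-C}(\mathsf N+\fd)\fd,
\]
where the $s$-integrals run over $\supp F'$. So $|Q(t_*)|\preceq\mathsf E$. Integrate from both ends and use $\sigma_0(t_*-t_1)\le1$. We obtain
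\begin{equation}\label{eq:mourre}
\int(\cB+\cD+|Q|)\,dt\lesssim\Lambda^{-8}\int\cN\,dt+\tO(\mathsf E).
\end{equation}
The same estimates show that the flat form $Q_0=\int\langle\hat g,\cH_\vk\hat g\rangle\,d\kappa$ differs from $Q$ by $O(\cB+\Lambda^{-8}\cN)$ and errors. Thus \eqref{eq:mourre} also holds with $Q_0$ in place of $Q$.

If $\beta\le1$, then \eqref{eq:co1} gives $\cN\lesssim|Q_0|+\Lambda\cD$. Hence $\int\cN\,dt\preceq\mathsf E$.

\medskip\noindent\emph{A second energy for $\beta>1$.}
Put $g_0=\chi_0(\Omega/H)\,g$ and $g_1=\cH g_0$. The operator $\cH$ is bounded on the region concerned, and $\norm{g-g_0}^2\lesssim\cB$. By Lemma~\ref{lem:error} and \eqref{eq:expand},
\begin{equation}\label{eq:g1}
\norm{g_1}^2\lesssim\cN+\cB,\qquad\norm{g_1-\cH_\vk g}\lesssim\cB^{1/2}+\Lambda^{-10}\cN^{1/2}.
\end{equation}
By \eqref{eq:ham}, $(D+\sigma)g_0+H\partial_{\hx}g_1=f_0$. Apart from terms that produce errors, $\norm{f_0}\lesssim\Lambda^2\sigma_0\cB^{1/2}$. Applying $\cH$ gives
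\[
(D+\sigma)g_1+H\partial_{\hx}\cH g_1=\dot\cH g_0+\cH f_0+[H\partial_{\hx},\cH]g_1 .
\]
The commutator is $\tO(\eps)$, since $(\partial_{\hx}+\partial_{\hx'})\Xi=\tO(\alpha\delta^2d)$ and $h\alpha\delta^2=\eps$. For $\beta>1$, the form $\cD$ is bounded and nonnegative. So Cauchy--Schwarz and Lemma~\ref{lem:error} give
\[
\norm{\dot\cH g_0}\lesssim\sigma_0\bigl(\Lambda^2(\cB+\cD)^{1/2}+\Lambda^{-10}\cN^{1/2}\bigr).
\]
The signs found above give $\langle g_1,\dot\cH g_1\rangle\le C\sigma_0\Lambda^{-10}\norm{g_1}^2$. Integrate the derivative of $\langle g_1,\cH g_1\rangle$ from $t_1$, and use \eqref{eq:mourre}. The result is
\[
\int\langle g_1,\cH g_1\rangle\,dt\le C\Lambda^{-2}\int\cN\,dt+\tO(\mathsf E).
\]
We have $B_1\,d\fm\ge0$. So \eqref{eq:g1} and \eqref{eq:mourre} give the same upper bound for the time integral of $\langle\cH_\vk g,\cH_\vk^2g\rangle$. By \eqref{eq:co2}, we again obtain $\int\cN\,dt\preceq\mathsf E$.

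\medskip\noindent\emph{Conclusion.}
For every $\beta$, \eqref{eq:mourre} now gives $\int\norm g^2dt\preceq h\mathsf E$. Together with \eqref{eq:thick1}, this yields
\[
\mathsf N^2\preceq h^{-1}\mathsf N^2+\eps^{-C}\fd(\mathsf N+\fd).
\]
Hence $\mathsf N\le\eps^{-C}\fd$, and \eqref{eq:ro} completes the proof.
\end{proof}

\subsection{The new solution and its particle map}
We now finish the proof of Theorem~\ref{thm:step}.

\medskip\noindent\emph{The exact solution.}
Mollify $\theta^a$ in space at scale $\eps^N$. The bounds \eqref{eq:approx} persist, and so does admissibility, by Lemma~\ref{lem:inverse}. For large $N$, Proposition~\ref{prop:shadow} gives an $\eps^{-C}$-admissible solution $\theta^+$.

By Lemma~\ref{lem:prop}(a), each fixed Sobolev norm of $\theta^+$ is at most $\eps^{-C}$. Interpolation gives $|\theta^+-\theta^a|_m\le\eps^{N/2-C}$. By the equations, the same holds for the first time derivative. We fix $N=N(M)$ so large that these differences can be ignored below.

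The initial datum is a mollified function plus $\chi_\Sigma\xi$. Hence its $H^m$ norm is at most $\eps^{-K}$ for every $m$, with $K$ depending only on $m$ and $M$, and with no further restriction on $\eps$. Lemma~\ref{lem:prop}(a) then gives the bounds $|\theta^+|_m\le\eps^{-K_m(M)}$.

If $t_1>0$, the initial increment is $\preceq a\eps^{-10k}+\eps^{N/2-C}$ in $H^k$. This is at most $\eps$ for $k\le\beta M/20$. It is supported near $\Gamma(0)$ and $\supp\nabla\bar\theta(0)$, as claimed.

\medskip\noindent\emph{The flow near the center line.}
Put $S=\varphi/\delta$, and consider $|X|+|S|\preceq1$. By \eqref{eq:tangential},
\[
\frac{dX}{d\tau}=\frac{w\,(u_1-v)}{\delta hw_*^2}=U'(0)S+\tO(\eps).
\]
Since $D_t\varphi=-(Y_t+\partial_x[\psi(x,Y)])/Y_s$, we also have
\[
\frac{dS}{d\tau}=-(1+\tO(\eps))\,\cR(q)+\tO(\eps),
\]
where $\cR$ is evaluated at $s=\delta S$. We subtract the value of $\cR$ at $s=1$, which vanishes to order $N$. This removes all the terms independent of $s$ in the proof of \eqref{eq:gain}. Since $\pi=0$ near $s=0$, that proof gives
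\[
\cR(q)=\partial_X\bigl[\cH_0\pi(0)-\cH_0\pi(1)\bigr]+\tO(\eps)=-c_1\partial_X\mu_0+\tO(\eps).
\]
All these estimates hold with derivatives. By \eqref{eq:wave0}, the variables $\st=\sA\tau$, $X$ and $\sv=U'(0)S/\sA$ satisfy \eqref{eq:newton} along the flow of $u^+$.

\medskip\noindent\emph{The next channel.}
Let $t_1^+=t_*-2\Lambda^3\eps/\sA$, and take the trajectory of Lemma~\ref{lem:neck}. Let $\Gamma^+(t_1^+)$ be the straight segment of length $w_*^3$ centered on it, in the direction $m=1$. Then $\frac12\le m\le2$ along the segment, and Lemma~\ref{lem:neck}(b) applies. In particular, the curve has length less than one until $t_*$.

A tangent vector has horizontal component $w_*^2\,dX/(\alpha w)$ and physical slope $Y_x+\tO(\alpha\delta)m$. So the slope is $\preceq\eps$, its time derivative is $\preceq1$, and the stretching rate is
\[
\sigma^+=\frac\sA\eps\,m+\tO(1).
\]
Along the level lines of $\varphi$, both components of $u$ have $x$-derivative $\preceq1$. This follows from \eqref{eq:tangential} and $u_2=Y_t+u_1Y_x+Y_sD_t\varphi$. Since $\operatorname{div}u=0$ and $Y_x=\tO(\eps)$, formula \eqref{eq:tangential} gives
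\[
\nabla u=h\left[\begin{pmatrix}0&U'(0)\\0&0\end{pmatrix}+\tO(\eps)\right],
\]
with the same bound for the derivatives of the remainder in $(\tau,X,S)$. In every frame rotated by an angle $\preceq\eps$, we therefore have $\Omega^+\asymp h$ and $|D\log\Omega^+|\preceq1$. This proves \eqref{eq:channel} with $\Lambda^2$ in place of $\Lambda$ and
\[
\sigma_0^+=\frac\sA{6\eps\Lambda^3},\qquad\sigma_0^+(t_*-t_1^+)=\frac13 .
\]
It also gives $\norm{\nabla u^+(t_*)}_{L^\infty}\ge1/\eps$. By Lemma~\ref{lem:neck}(c), the midpoint is stretched by at least $\exp(\Lambda^3)$.

It remains to follow the midpoint backward. While the wave is present, Lemma~\ref{lem:neck}(a) bounds the linearized flow, and the particle stays in $|\varphi|\preceq\delta$. Before that, $\varphi$ is transported also near the center line, and \eqref{eq:stretch} applies. Before $t_1$, the linearized flow is $\preceq1$. Thus $|\nabla\Phi^+|\le\eps^{-C}$ along this trajectory up to $t_1^+$. The trajectory stays where $\chi=1$ and $|\varphi|<1/4$. So its label is at distance at least $\eps^C$ from $\Sigma^+$, provided that Proposition~\ref{prop:shadow} was applied with a large enough power of $1/\eps$, independent of $N$.

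Shortening the segment to length $\eps^{C}$ extends these properties to all its points. Hence $\Gamma^+$ is the required channel, and Theorem~\ref{thm:step} is proved.\qed

\section{The inductive construction}\label{sec:ind}

\subsection{The stationary solution}
\begin{proposition}\label{prop:base}
For all sufficiently small $\eps$, there is an $(M_0,\eps)$-stage.
\end{proposition}
\begin{proof}
A radial $\bar\theta\in C_c^\infty$ is stationary. Suppose that it vanishes near the unit circle, and let $\varpi(r)$ be its angular velocity. For a small central bump, $(\varpi(1),\partial_r\varpi(1))$ is nearly proportional to $(1,-2-\beta)$. For a large ring it is nearly proportional to $(1,0)$, since $\Delta G\ne0$. Combining the two, we can arrange $\varpi(1)=0$ and $\partial_r\varpi(1)=-1$.

Fix a point at a radius slightly less than one. There $\det\nabla\bar u=\varpi(\varpi+r\partial_r\varpi)<0$. In a frame along the expanding direction,
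\[
\nabla\bar u=\begin{pmatrix}\lambda&\Omega\\0&-\lambda\end{pmatrix},\qquad\lambda\asymp\varpi^{1/2},\qquad\Omega\approx1 .
\]
Along the trajectory this matrix rotates with angular velocity $\varpi$. So $|D_t\nabla\bar u|\le C\varpi\le\beta\lambda/100$, if the radius is close enough to one.

Take $t_1=0$ and $t_*=\Lambda^{-13}$. Let $\Gamma(0)$ be the segment of length $\Lambda^{-13}$ through the point, in the expanding direction. Then \eqref{eq:channel} holds with $\sigma_0=\lambda/2$. By \eqref{eq:comm} and Gronwall's inequality, $\bar\theta$ is $P$-admissible with $P=\Lambda^{14}$. Put
\[
\log\bar w(0,x)=-\Lambda\bigl(10+(M_0-10)\chi_0(10\Lambda^{13}x)\bigr),
\]
where $x$ is measured from the midpoint. Let $x_*$ be the final position of the midpoint. Then \eqref{eq:width} holds, and Theorem~\ref{thm:step} applies.
\end{proof}

\subsection{The inductive step}
\begin{proposition}\label{prop:induct}
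For each $M\ge M_0$ there is $\eps_*(M)>0$ with the following property. Let $\theta$ be an $(M,\eps_0)$-stage with $\eps_0\le\eps_*(M)$. Let $M'\in\{M,M+1\}$ and $\eps=\exp(-\log^2\eps_0)$. Then there is an $(M',\eps)$-stage $\theta^+$ with
\[
\norm{\theta^+(0)-\theta(0)}_{H^k}\le\eps\qquad\text{for }k\le\beta M/20,
\]
and $\supp\theta^+(0)\cup\Gamma^+(0)$ lies within $\eps_0$ of $\supp\theta(0)\cup\Gamma(0)$.
\end{proposition}
\begin{proof}
Every fixed power of $1/\eps_0$ is $\preceq1$. Since $\Lambda=\log^2\eps_0$, the stage has a $(\Lambda,P)$-channel with $P\preceq1$. Its midpoint is stretched by $\exp(\Lambda^{3/2})$, which exceeds $\eps^{-M'}$.

The final curve has length at most one. So each outer third of $\Gamma(t_1)$ contains a point whose stretching factor is at most $3P$. As in the proof of Lemma~\ref{lem:slow}, the logarithm of the stretching factor has $x$-derivative $\preceq1$. Hence the factor remains $\preceq1$ within distance $P^{-C}$ of these two points. We cut the segment at them.

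Stop at the first time $t_*'$ when the stretching factor reaches $\eps^{10-M'}$ somewhere on this curve, and let $x_*$ be such a point. Since $|\nabla u|\preceq1$, we have $(t_*'-t_1)^{-1}\preceq1$. With $\bar w(t_1)=\eps^{10}$ and a larger $P\preceq1$, all of \eqref{eq:width} holds.

The restriction of $\theta$ to $[0,t_*']$ is still admissible with a constant $\preceq1$. Indeed, given $r$, continue it past $t_*'$ by $\cL r=0$ and cut it off within a time $P^{-C}$. By \eqref{eq:comm}, its $L^2$ norm at most doubles during that time. Now apply Theorem~\ref{thm:step}. The rates in its hypotheses depend only on the constants $K_m(M)$, so the threshold depends only on $M$.
\end{proof}

\subsection{Uniform choice of parameters}
Take the stage of Proposition~\ref{prop:base}, with $\eps_0\le\min(\eps_*(M_0),\mathrm e^{-2})$. Put $\eps_{j+1}=\exp(-\log^2\eps_j)$ and
\[
M_{j+1}=\begin{cases}M_j+1&\text{if }\eps_{j+1}\le\eps_*(M_j+1),\\ M_j&\text{otherwise.}\end{cases}
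\]
Then $\eps_j\le\eps_*(M_j)$ for every $j$, $\sum\eps_j<\infty$, and $M_j\to\infty$. Proposition~\ref{prop:induct} gives $(M_j,\eps_j)$-stages $\theta_j$ on intervals $[0,T_j]$, with $T_j\le1$.

\subsection{The limiting argument}
\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
For each $k$, we have $\norm{\theta_{j+1}(0)-\theta_j(0)}_{H^k}\le\eps_{j+1}$ for all large $j$. The supports stay in a fixed ball. So $\theta_j(0)$ converges in every $H^k$ to some $\theta_{\rm in}\in C_c^\infty(\R^2)$. Its lifespan $T_*$ is positive by the local theory.

Suppose that $T_*>1$. By continuous dependence, the solutions with data $\theta_j(0)$ exist on $[0,1]$ for large $j$, and are bounded there in $H^4$. By uniqueness they agree with $\theta_j$ on $[0,T_j]$. But
\[
\norm{\theta_j(T_j)}_{H^4}\gtrsim\norm{\nabla\cT\theta_j(T_j)}_{L^\infty}\ge\eps_j^{-1}\to\infty .
\]
This contradiction shows that $T_*\le1$. The divergence of the $H^4$ norm follows from the continuation criterion, and the $L^p$ norms are conserved because the flow preserves area.
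\end{proof}

\end{document}
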